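\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\bfa}{\mathbf{a}}
\newcommand{\bfk}{\mathbf{k}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sQ}{\mathsf{Q}}
\newcommand{\pres}{p_{\mathrm{res}}}
\DeclareMathOperator*{\av}{av}
\DeclareMathOperator{\Dec}{Dec}
\DeclareMathOperator{\dist}{dist}

\begin{document}
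\title[Decoupling with logarithmic loss]{Decoupling with logarithmic loss for Arkhipov--Chubarikov--Karatsuba systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We replace the factor $\delta^{-\epsilon}$ in the $\ell^pL^p$ decoupling inequalities of Guo and Zorin-Kranich by a power of $\log(1/\delta)$. The result holds in every dimension and degree and for all $p$, critical exponents included, apart from one exponent in one family of ruled surfaces. The mean values of the associated multidimensional Weyl sums are thereby determined up to logarithms.

The proof identifies the cases of equality in the Bourgain--Demeter--Guth iteration and treats them by arguments that lose only a constant.
\end{abstract}
\maketitle

\section{Introduction}

Sharp decoupling inequalities were obtained for the moment curve by Bourgain, Demeter, and Guth \cite{BDG}, and for Parsell--Vinogradov manifolds by Guo and Zhang \cite{GZ}. Guo and Zorin-Kranich \cite{GZK} treated a larger class that contains the systems of Arkhipov, Chubarikov, and Karatsuba \cite{ACK}. All these inequalities carry a factor $C_\epsilon\delta^{-\epsilon}$. For the parabola, Guth, Maldague, and Wang \cite{GMW} reduced it to a power of $\log(1/\delta)$. The optimal power was recently found for the parabola \cite{Par} and, by Lai and Xu \cite{LX}, for the paraboloid in $\R^3$. See also \cite{Sub} for subcritical estimates on curved hypersurfaces, and Schippa \cite{Sch} for an explicit subpolynomial loss on the cubic moment curve. We obtain a logarithmic loss for the manifolds of \cite{GZK} in all dimensions and degrees.

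In Section~\ref{sec:BG} we prove an inequality, Theorem~\ref{thm:step}, that passes through a fixed proportion of all dyadic scales at bounded cost. Its main input is a dichotomy for transverse contributions, proved in Section~\ref{sec:equality}. The other inputs are two estimates without loss, proved in Section~\ref{sec:lossless}. Section~\ref{sec:conclusion} contains the iteration.

\subsection{Notation and statement of the main result}
Let $\bfk=(k_1,\dots,k_d)$ with $1\le k_1\le\dots\le k_d$, and let
\[
\D:=\{\bfa\in\{0,1,\dots\}^d : a_j\le k_j \text{ for all } j,\ 1\le|\bfa|\le k\}.
\]
Without changing $\D$ we may assume $k_d\le k\le|\bfk|$. We also assume $k\ge2$, since there is no loss in degree one. Put $N:=|\D|$, $\K:=\sum_{\bfa\in\D}|\bfa|$, and $\Phi(t):=(t^\bfa)_{\bfa\in\D}\in\R^N$. Let $\HH_j$ be the sum of $|\bfa|$ over those $\bfa\in\D$ with $a_{j+1}=\dots=a_d=0$, so that $\HH_d=\K$.

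Let $\PP_n$ be the partition of $[0,1]^d$ into dyadic cubes of side $\delta=2^{-n}$. For $\theta\in\PP_n$ with lowest corner $c_\theta$, set
\[
\U(\theta):=\Big\{\Phi(c_\theta)+\sum_{\bfa\in\D}\zeta_\bfa\,\partial^\bfa\Phi(c_\theta)/\bfa! \ :\ |\zeta_\bfa|\le2\delta^{|\bfa|}\Big\}.
\]
We write $\av$ for an average over a finite set. Let $\Dec(p,\delta)$ be the best constant in
\[
\Big\|\sum_{\theta\in\PP_n}F_\theta\Big\|_p\le\Dec(p,\delta)\Big(\av_{\theta\in\PP_n}\|F_\theta\|_p^p\Big)^{1/p},
\qquad \operatorname{supp}\widehat{F_\theta}\subseteq\U(\theta).
\]
The main result of \cite{GZK} is that, for $2\le p<\infty$,
\begin{equation}\label{eq:GZK}
\Dec(p,\delta)\lesssim_\epsilon\delta^{-\gamma(p)-\epsilon},\qquad
\gamma(p):=\max\Big(\frac d2,\ \max_{1\le j\le d}\Big(j+\frac{d-j-\HH_j}{p}\Big)\Big).
\end{equation}
The terms with $j\le d/2$, omitted there, never exceed $d/2$. Let $p_-$ be the largest $p$ with $\gamma(p)=d/2$, and let $p_+$ be the smallest $p$ with $\gamma(p)=d-\K/p$.

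We call the system $\D$ \emph{exceptional} if $d=2$ and $\bfk=(1,k)$. We call the pair $(\D,p)$ exceptional if, in addition, $p=k(k+1)$.

\begin{theorem}\label{thm:main}
Let $2\le p<\infty$, and suppose that the pair $(\D,p)$ is not exceptional. Then there is $C=C(\D,p)$ such that
\[
\Dec(p,\delta)\le C\,\delta^{-\gamma(p)}\big(\log(2/\delta)\big)^{C}.
\]
The logarithm can be omitted if $p>p_+$, and also if $p<p_-$ and $(d,k_1)\ne(2,1)$.
\end{theorem}

\begin{example}
For $d\le2$ there is a single critical exponent $p_-=p_+=2\K/d$. For the two-dimensional Parsell--Vinogradov system $\bfk=(k,k)$ it equals $k(k+1)(k+2)/3$.
\end{example}

\begin{example}
For $d\ge3$ there can be several critical exponents. The system $\bfk=(2,2,2)$, $k=6$ has $p_-=34$ and $p_+=64$. The Parsell--Vinogradov system with $d=3$, $k=5$ has $p_-=138$ and $p_+=141$. Between these exponents, $\gamma$ is determined by functions carried by a plane.
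\end{example}

\subsection{Consequences for multidimensional Vinogradov systems}
Let $J_s(X)$ count the solutions of
\[
x_1^\bfa+\dots+x_s^\bfa=y_1^\bfa+\dots+y_s^\bfa\qquad(\bfa\in\D)
\]
with $x_i,y_i\in\{1,\dots,X\}^d$. As recalled in \cite[Section 1.2]{GZK}, we have $J_s(X)\lesssim\Dec(2s,\delta)^{2s}$ with $\delta\sim1/X$. The lower bound below is due to Parsell, Prendiville, and Wooley \cite{PPW}; see \cite[Section 5]{GZK}.

\begin{corollary}
If $(\D,2s)$ is not exceptional, then for $X\ge2$
\[
X^{2s\gamma(2s)}\lesssim J_s(X)\lesssim X^{2s\gamma(2s)}(\log X)^C.
\]
\end{corollary}

Some logarithm is needed in general, because $J_3(X)\gtrsim X^3\log X$ for the parabola.

\subsection{Relation to previous works}
The estimate \eqref{eq:GZK} is an input of our proof. From \cite{GZK} we also take a rank estimate and the linear algebra of the Bourgain--Demeter--Guth iteration, including a limiting device that is credited there to Tao.

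We run the Bourgain--Guth argument \cite{BG} at a scale that is a small power of $\delta$. The new point is that a transverse contribution can nearly saturate \eqref{eq:GZK} in only two ways. Either its large values are isolated, or they fill most of a large cube. Both the proof of this dichotomy and the treatment of the second case use the high-low decomposition of square functions from \cite{GMW}.

Isolated values are handled by a restriction estimate, in the spirit of Tao's $\epsilon$-removal lemma \cite{Tao}. For $p>p_+$ we add a covering argument of the kind used by Kleinbock and Margulis \cite{KM}. The slicing in Appendix~\ref{sec:restriction} is close to that of Oberlin \cite{Obe}, and the treatment of subvarieties develops those in \cite{GZ,GOZZK}.

\subsection{Open problems}
We do not improve \eqref{eq:GZK} for exceptional pairs. There a third kind of function saturates the inequality, with constructive interference in $t_1$ and square root cancellation in $t_2$, and our dichotomy does not cover it. Since we argue by compactness, we obtain no value for $C$. We also do not know for which $p\in[p_-,p_+]$ a logarithm is necessary.

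\section{Reduction to transverse contributions}\label{sec:BG}

\subsection{Localization and affine scaling}
For $A\ge1$, define $\U_A(\theta)$ like $\U(\theta)$, with $A$ in place of $2$. By the binomial theorem, $\U_A(\theta)\subseteq\U_A(\tau)$ whenever $\theta\subseteq\tau$, and $\U_A(\theta)\subseteq\U(\tau)$ if $\tau$ lies $C_A$ generations above $\theta$.

A \emph{function of scale $n$} is a sum $F=\sum_{\theta\in\PP_n}F_\theta$ with $\widehat{F_\theta}$ supported in $\U_A(\theta)$. It is \emph{carried} by the cubes with $F_\theta\neq0$. All statements hold for every $A$, with constants depending on $A$. Put $F_\tau:=\sum_{\theta\subseteq\tau}F_\theta$. Then $F$ also has scale $b$ for every $b\le n$, and we write
\[
[F]_b:=\Big(\sum_{\tau\in\PP_b}\|F_\tau\|_p^p\Big)^{1/p}.
\]
The exponents that go with this normalization are
\[
\Gamma_0:=\frac d2-\frac dp,\qquad \Gamma_j:=j-\frac{j+\HH_j}{p}\quad(1\le j\le d),\qquad \Gamma_*:=\max_{j\ge1}\Gamma_j,
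\]
and $\Gamma:=\max(\Gamma_0,\Gamma_*)=\gamma-d/p$. By affine scaling, \eqref{eq:GZK} gives
\begin{equation}\label{eq:eps}
[F]_a\lesssim_\epsilon2^{(\Gamma+\epsilon)(b-a)}[F]_b,\qquad a\le b\le n.
\end{equation}
Let $\widehat{\psi_\theta}$ be affine images of a fixed bump function, equal to $1$ on $\U_A(\theta)$ and supported in $\U_{2A}(\theta)$. Decoupling inequalities amount to bounds for the operator $(G_\theta)\mapsto\sum G_\theta*\psi_\theta$, so they can be interpolated. In particular, \eqref{eq:eps} is locally uniform in $p$.

Fix $w\sim(1+|x|)^{-4N}$ with $\int w=1$ and $\hat w$ supported in the unit ball, and put $w_r:=2^{-Nr}w(2^{-r}\cdot)$. Let $Q_r(x)$ be the dyadic cube of side $2^r$ containing $x$, and let $\E_r\Psi(x)$ be the mean of $\Psi$ on it. Put $F^*(x):=\sup_{Q_0(x)}|F|$. Since $\hat F$ has bounded support, $(F^*)^q\lesssim|F|^q*w$ for each $q>0$. For $\mu,\Psi\ge0$ with $\int\mu\le1$ and for $r\le r'$, Markov's inequality shows that each of the bounds
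\begin{equation}\label{eq:markov}
\frac{\E_r\Psi}{\E_{r'}\Psi}\le\Lambda\,\frac{\E_r\mu}{\E_{r'}\mu},\qquad
\E_r\Psi\le\Lambda\,\E_r\mu\int\Psi
\end{equation}
holds outside a set of $\mu$-measure at most $1/\Lambda$.

For $J\subsetneq\{1,\dots,d\}$, let $\D^J$ consist of the monomials in the variables $t_j$, $j\in J$, and let $\pi_J:\R^d\to\R^J$ be the coordinate projection. The exponents of $\D^J$ satisfy
\begin{equation}\label{eq:faces}
\Gamma^J_j\le\Gamma_j\quad(1\le j\le|J|),\qquad \Gamma_0^J<\Gamma_0\quad(p>2).
\end{equation}
The slices of $F$ parallel to $\R^{\D^J}$ are functions of scale $n$ for $\D^J$. If $\pi_J$ has bounded multiplicity on the cubes of $\PP_b$ that carry $F$, then the integral of $[\,\cdot\,]_b^p$ over all slices is $O([F]_b^p)$. If $\D^J$ has degree one, then \eqref{eq:eps} holds for it with $\epsilon=0$, by interpolation between $p=2$ and $p=\infty$.

Finally, $\Gamma_j$ is strictly concave in $j\in\{1,\dots,d\}$. Indeed, replacing $t_j$ by $t_{j+1}$ maps the monomials counted in $\HH_j-\HH_{j-1}$ injectively to those counted in $\HH_{j+1}-\HH_j$, and it misses $t_jt_{j+1}$.

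\subsection{Transversality}
Let $\D_l:=\{\bfa\in\D:|\bfa|\le l\}$, $n_l:=|\D_l|$, and $\K_l:=\sum_{\bfa\in\D_l}|\bfa|$. Let $V^{(l)}(t)$ be the span of the vectors $\partial^\bfa\Phi(t)$ with $\bfa\in\D_l$. The Brascamp--Lieb constant of a datum $(V_i,\rho_i)_i$ is the best $C$ in
\[
\int_{\R^N}\prod_i f_i(\pi_{V_i}x)^{\rho_i}\,dx\le C\prod_i\Big(\int_{V_i}f_i\Big)^{\rho_i},\qquad f_i\ge0,
\]
where $\pi_V$ is the orthogonal projection. By \cite{BCCT}, it is finite exactly when $\sum\rho_i\dim V_i=N$ and $\dim W\le\sum\rho_i\dim\pi_{V_i}W$ for all subspaces $W$. We fix a large integer $M$ and a small rational $\vartheta>0$, both depending on $\D$.

\begin{definition}\label{def:transverse}
Cubes $\sigma_1,\dots,\sigma_M$ are \emph{$\nu$-transverse} if, for all $t^{(i)}\in\sigma_i$, the following data have constant at most $1/\nu$.
\begin{enumerate}
\item[(A)] For each $1\le l<k$, the spaces $V^{(l)}(t^{(i)})$ with exponents $N/(n_lM)$.
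\item[(B)] If $\D$ is not exceptional, the spaces $V^{(1)}(t^{(i)})$ with exponents $(1-\vartheta)N/(dM)$, together with an arbitrary subspace of dimension $d+1$ with exponent $\vartheta N/(d+1)$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:transverse}
Let $L$ and then $\kappa$ be large integers. Every $\mathcal S\subseteq\PP_{L\kappa}$ either contains a $2^{-L\kappa}$-transverse tuple, or lies within $O(2^{-\kappa})$ of the zero set of a non-zero polynomial of bounded degree.
\end{lemma}

\begin{proof}
Let $0\ne W\ne\R^N$ and $1\le l<k$. By \cite[Theorems 2.5 and 4.1]{GZK},
\[
\dim\pi_{V^{(l)}(t)}W>\frac{n_l}{N}\dim W
\]
for $t$ outside a hypersurface of bounded degree. The only exception is one subspace for each exceptional system, and for it the non-strict inequality holds for all $t$. If the points $t^{(i)}$ have algebraically independent coordinates, then such a hypersurface contains $O(1)$ of them, uniformly in $M$. Hence all data (A) and (B) are finite at these points, provided that $M$ is large and $\vartheta$ is small.

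Let $\beta(t^{(1)},\dots,t^{(M)})$ be the least reciprocal of their constants. This function is continuous by \cite{BBCF}. It is semialgebraic, because the exponents are rational and the constants are suprema over Gaussians \cite{Lieb}. Its zero set has empty interior, so it lies in the zero set of a polynomial $\Theta\ne0$. By the \L ojasiewicz inequality \cite{BCR}, $\beta\gtrsim|\Theta|^C$ on $[0,1]^{dM}$.

Let $P\neq0$ be a polynomial of degree $D$. Let $Z$ be the zero set of the product of $P$ and all its non-zero derivatives, and put $\rho:=\min(1,\dist(t,Z))$. We claim that $|P(t)|\gtrsim\rho^D\|P\|$ for bounded $t$. This is clear if the constant term dominates. Otherwise $\|\partial_jP\|\gtrsim\|P\|$ for some $j$. Both $P$ and $\partial_jP$ keep their signs on the segment between $t\pm\rho e_j/2$, and the claim follows by integration and induction on $D$.

Suppose that the second alternative of the lemma fails. By the claim, we can choose centres $t^{(1)},\dots,t^{(M)}$ of cubes in $\mathcal S$, one after another, so that $|\Theta|\gtrsim2^{-\kappa M\deg\Theta}$ there. For large $L$ this bound persists on the product of the cubes.
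\end{proof}

\emph{For the rest of Sections~\ref{sec:BG} and~\ref{sec:equality}, fix $p_0>2$ such that $(\D,p_0)$ is not exceptional.} The following dichotomy is proved in Section~\ref{sec:equality}.

\begin{theorem}\label{thm:dichotomy}
For every $\eta>0$ there is $\epsilon>0$ such that the following holds for all large $m$ and all $p\in[p_0-\epsilon,p_0]$. Let $F_1,\dots,F_M$ be functions of scale $m$ with $[F_i]_m\le2^{-\Gamma(p)m}$, carried by $2^{-\epsilon m}$-transverse dyadic cubes of side at least $2^{-\epsilon m}$. Let $\mu\ge0$ be constant on unit cubes, with $\int\mu\le1$. Then, outside a set of $\mu$-measure at most $2^{-\epsilon m}$, every $x$ with
\begin{equation}\label{eq:dominated}
\mu(x)^{2/p}\le2^{\epsilon m}\min_i|F_i|^2*w(x)
\end{equation}
admits an integer $r\in[\epsilon m,m]$ for which one of the following holds:
\begin{enumerate}
\item[(i)] $\Gamma(p_0)=\Gamma_d(p_0)$ and $\E_r\mu(x)\le2^{(\eta-N)r}\mu(x)$;
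\item[(ii)] $\Gamma(p_0)=\Gamma_0(p_0)$ and $\E_r\mu(x)\ge2^{-\eta r}\mu(x)$.
\end{enumerate}
\end{theorem}

\subsection{Dimensional reduction}
A \emph{$j$-set} is a semialgebraic subset of $\R^d$ of dimension at most $j$ and of bounded complexity. A cube $\tau\in\PP_b$ is \emph{near} $Z$ if $\dist(\tau,Z)\lesssim2^{-b}$. Later constants may depend on the bounds implicit in these two notions, but not on the sets themselves.

\begin{lemma}\label{lem:graphs}
Let $Z$ be a $j$-set with $1\le j<d$, and let $\kappa\ge0$. The cubes of $\PP_\kappa$ near $Z$ can be split into one family near a $(j-1)$-set and $O(1)$ families $\mathcal G$, each of which has a set $J$ with $|J|=j$ and the following properties.
\begin{enumerate}
\item For every $b\ge\kappa$, the map $\pi_J$ has bounded multiplicity on the cubes of $\PP_b$ that are near $Z$ and lie in $\bigcup\mathcal G$.
\item If $Y\subset\R^J$ is a hypersurface of bounded degree, then the cubes of $\mathcal G$ whose projections are near $Y$ are near a $(j-1)$-set.
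\end{enumerate}
\end{lemma}

\begin{proof}
Fix a small $\epsilon_0=\epsilon_0(d)$. By semialgebraic stratification \cite{BCR}, $Z$ is covered by a $(j-1)$-set $Z'$ and $O(1)$ $j$-sets $Z_i$ with $\overline{Z_i}\setminus Z_i\subseteq Z'$. We can arrange that $Z_i$ is the graph of a $C^1$ map on an open subset of some $\R^{J_i}$, whose derivative is within $\epsilon_0$ of a linear map $L_i$ with $\|L_i\|\le C_d$. For $z\in Z_i$, the domain of this map contains the ball of radius $c_d\dist(z,Z')$ about $\pi_{J_i}z$.

Put $\rho:=2^{-\kappa}$, and take constants $C_2\gg C_1\gg1$. Let $Z''$ be the union of $Z'$ and the relative boundaries in $Z_i$ of the sets $\{z\in Z_i:\dist(z,Z_{i'})<C_1\rho\}$. This is a $(j-1)$-set. The cubes within $C_2\rho$ of it form the first family. Each remaining cube $\tau$ is near some $Z_i$. We put it in $\mathcal G_i$ and take $J=J_i$. Around $\tau$, the set $Z_i$ is a Lipschitz graph over a ball of radius $cC_2\rho$. This gives (1) for $b=\kappa$, and it gives (2) with the set $Z_i\cap\pi_J^{-1}Y$.

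Suppose that $\tau$ is also near $Z_{i'}$. By the choice of $Z''$, a disc of radius $cC_2\rho$ in $Z_i$ stays within $C_1\rho$ of $Z_{i'}$. Comparing chords, we see that the graphs of $L_i$ and $L_{i'}$ make an angle $O(\epsilon_0+C_1/C_2)$. Hence $\pi_J$ is also bi-Lipschitz on the part of $Z_{i'}$ around $\tau$. This gives (1) for $b>\kappa$.
\end{proof}

\subsection{Bourgain--Guth argument}\label{sec:step}
We call $x$ \emph{$(r,\eta)$-isolated}, respectively \emph{$(r,\eta)$-flat}, if
\[
\int_{Q_r(x)}(F^*)^p\le2^{\eta r}F^*(x)^p,\qquad\text{respectively}\qquad |F(x)|^2\le2^{\eta r}|F|^2*w_r(x).
\]
The symbols $\omega_b$ denote non-negative weights with $\sum_b\omega_b\le1$ that do not depend on $F$. The next two results are proved in Section~\ref{sec:lossless}.

\begin{proposition}\label{prop:isolated}
Suppose that $p_0\ge p_+$. Let $\eta$ be small, $p\le p_0$ close to $p_0$, and $r$ large. If $F$ has scale $r$ and $X$ is its set of $(r,\eta)$-isolated points, then
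\[
\int_X|F|^p\lesssim\sum_{r/(5k)\le b\le r}\omega_b2^{p\Gamma_db}[F]_b^p.
\]
\end{proposition}

\begin{proposition}\label{prop:large}
For $p>p_+$, the estimate \eqref{eq:eps} holds with $\epsilon=0$.
\end{proposition}

\begin{theorem}\label{thm:step}
Suppose that $\Gamma_*(p_0)=\Gamma(p_0)$, and let $\eta>0$. There is $c>0$ such that, for large $m$, for $p\in[p_0-c,p_0]$, and for $F$ of scale $m$,
\begin{equation}\label{eq:step}
\int_{\R^N\setminus\Omega}|F|^p\lesssim\sum_{cm\le b\le m}\omega_b2^{p\Gamma_*(p)b}[F]_b^p,
\end{equation}
uniformly in $p$. Here $\Omega=\emptyset$ if $\Gamma_0(p_0)<\Gamma(p_0)$. Otherwise $\Omega$ is the set of points that are $(r,\eta)$-flat for some $r\in[cm,m]$.
\end{theorem}

\begin{proof}[Proof assuming Theorem~\ref{thm:dichotomy} and Propositions~\ref{prop:isolated} and~\ref{prop:large}]
We may assume that $\eta$ is small, and that the theorem is known in lower dimensions. A term $2^{(p\Gamma(p)-c)m}[F]_m^p$ will be called \emph{negligible}. For $p$ close to $p_0$ it is allowed on the right-hand side of \eqref{eq:step}.

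Let $j\ge1$ be the largest index with $\Gamma_j(p_0)=\Gamma(p_0)$. For $i=j-1,\dots,d$ in turn, we prove \eqref{eq:step} for functions carried by cubes near an $i$-set, with $\Omega=\emptyset$ if $i<d$.

\emph{The case $i=j-1$.} We show that in fact
\begin{equation}\label{eq:thin}
\|F\|_p\lesssim2^{\Gamma_*(p)m}[F]_m.
\end{equation}
By repeated use of Lemma~\ref{lem:graphs} with $\kappa=m$, we may assume that some $\pi_J$ with $|J|\le j-1$ has bounded multiplicity on the cubes carrying $F$. The case $J=\emptyset$ is trivial. Otherwise we work on slices. If $\D^J$ has degree one or $\Gamma^J(p_0)<\Gamma(p_0)$, we use \eqref{eq:eps}. In the remaining case, \eqref{eq:faces} and strict concavity show that $|J|=j-1$ and that $\Gamma^J_{j-1}$ is the only term attaining $\Gamma^J(p_0)$. Then $p_0>p_+(\D^J)$, and Proposition~\ref{prop:large} applies.

\emph{The case $i=j<d$.} For $|J|=j$, functions for the system $\D^J$ satisfy \eqref{eq:step} with $\Omega=\emptyset$. This follows from \eqref{eq:eps} if $\D^J$ has degree one or $\Gamma^J(p_0)<\Gamma(p_0)$, and otherwise from \eqref{eq:faces} and the theorem for $\D^J$. Let $c$ be a constant that works for all such $J$, and apply Lemma~\ref{lem:graphs} with $\kappa=\lfloor cm\rfloor$. We estimate the first family by \eqref{eq:thin} at scale $\kappa$, and each family $\mathcal G$ on slices. The latter estimates involve only scales $b\ge\kappa$. At these scales, the pieces of $\sum_{\tau\in\mathcal G}F_\tau$ are pieces of $F$, and $\pi_J$ has bounded multiplicity.

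\emph{The case $i>j$ or $i=d$.} Let $\kappa:=\lfloor c'm\rfloor$ with $c'$ small. If $i<d$, apply Lemma~\ref{lem:graphs}. If $i=d$, use the single family $\mathcal G=\PP_\kappa$, with $\pi_J$ the identity. Tile $\R^N$ by dyadic cubes $B$ of side $2^{k\kappa}$. Let $\phi_B$ be adapted Schwartz functions with $|\phi_B|\ge1$ on $B$ and Fourier support in $B(0,2^{-k\kappa})$. Then $F\phi_B$ has scale $\kappa$, with a larger $A$, and $\sum_B|\phi_B|^p\lesssim1$. Call $\sigma\in\PP_{L\kappa}$ \emph{significant} for $B$ if
\[
\|F_\sigma\phi_B\|_p\ge2^{-2dL\kappa}[F\phi_B]_\kappa.
\]
Call $B$ \emph{broad} if some $\bigcup\mathcal G$ contains significant cubes $\sigma_1,\dots,\sigma_M$ whose projections are $2^{-L\kappa}$-transverse for $\D^J$. Otherwise call $B$ \emph{narrow}.

Let $B$ be narrow, and let $\tilde F$ be the sum of those $F_\tau$, $\tau\in\PP_\kappa$, for which $\tau$ contains a significant cube. The remaining $\tau$ satisfy
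\begin{equation}\label{eq:insignificant}
\sum_\tau\|F_\tau\phi_B\|_p\le2^{-dL\kappa}[F\phi_B]_\kappa.
\end{equation}
Hence $[\tilde F\phi_B]_b$ and $[F\phi_B]_b$ differ by at most $[F\phi_B]_\kappa$ for every $0\le b\le\kappa$. By Lemmas~\ref{lem:transverse} and~\ref{lem:graphs}, $\tilde F$ is carried by cubes of $\PP_\kappa$ near an $(i-1)$-set. We apply the case $i-1$ to $\tilde F\phi_B$ at scale $\kappa$ and sum over $B$.

Let $B$ be broad, let $x\in B$, and let $s\in\{2,p/M\}$. Bernstein's inequality and the definition of significance give
\begin{equation}\label{eq:broad}
F^*(x)^s\le2^{C\kappa}\|F_{\sigma_\nu}\phi_B\|_p^s\le2^{C'\kappa}|F_{\sigma_\nu}|^s*w(x),\qquad1\le\nu\le M.
\end{equation}
There are at most $2^{C\kappa}$ tuples $(\sigma_\nu)$. The gains below do not depend on $c'$, so they absorb these factors if $c'$ is small.

Suppose first that $i<d$. We claim that transversely carried functions $f_\nu$ for $\D^J$ satisfy
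\[
\int\prod_\nu|f_\nu|^{p/M}\le2^{(p\Gamma(p)-c)m}\sum_\nu[f_\nu]_m^p.
\]
If $\Gamma^J(p_0)<\Gamma(p_0)$, this follows from \eqref{eq:eps}. Otherwise neither (i) nor (ii) can hold for $\D^J$, by \eqref{eq:faces} and because $i>j$. Normalize $\max_\nu[f_\nu]_m=2^{-\Gamma(p)m}$ and apply Theorem~\ref{thm:dichotomy} with $\mu=2^{-\epsilon m/2}\min_\nu(f_\nu^*)^p$. This gives $\int\min_\nu|f_\nu|^p\le2^{-\epsilon m/2}$, and the claim follows from H\"older's inequality and \eqref{eq:eps}. Now apply the claim to slices of translates of the $F_{\sigma_\nu}$. By \eqref{eq:broad} with $s=p/M$, the broad cubes make a negligible contribution.

Suppose now that $i=d$. Normalize $[F]_m=2^{-\Gamma(p)m}$. For each tuple, apply Theorem~\ref{thm:dichotomy} with $\eta/3$ in place of $\eta$ and with $\mu=2^{-\epsilon'm}(F^*)^p$, where $\epsilon'=\eta\epsilon/10$. We have $\int\mu\le1$ by \eqref{eq:eps}, and \eqref{eq:dominated} follows from \eqref{eq:broad}. In case (i), the point is $(r',\eta)$-isolated, where $r'$ is the largest power of two not exceeding $r$. In case (ii), use \eqref{eq:markov} with $\Psi=(F^*)^2$, the scales $0$ and $r$, and $\Lambda=2^{\eta r/3}$. Outside the set where that bound fails, the point is $(r,\eta)$-flat. We have shown the following.
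\begin{itemize}
\item[$(*)$] Apart from a set with negligible contribution, every point of a broad cube lies in $\Omega$ or is $(r,\eta)$-isolated for a power of two $r\in[cm,m]$. The second possibility is needed only if $p_0\ge p_+$.
\end{itemize}
There are $O(1)$ such $r$, and Proposition~\ref{prop:isolated} completes the proof.
\end{proof}

\section{Equality in the induction on scales}\label{sec:equality}

In this section we prove Theorem~\ref{thm:dichotomy}.

\subsection{Notation}
Suppose that the theorem fails for some $\eta$. Then there is a sequence of counterexamples with $\epsilon\to0$. In each of them we take $m$ so large that constants depending on $\epsilon$, and fixed powers of $m$, are below $2^{\epsilon m}$. We will use \eqref{eq:markov} with $\Lambda=2^{2\epsilon m}$ for a list of $m^{O(1)}$ triples $(\Psi,r,r')$ that does not depend on $x$. We can therefore fix a point $x$ with $\mu(x)>0$ that satisfies \eqref{eq:dominated} and all these bounds, and for which (i) and (ii) fail for every $r\in[\epsilon m,m]$.

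Logarithms are to base $2$. For integers $\epsilon m\le b\le m$ and $0\le r\le m$, put
\begin{align*}
\Delta(r)&:=\log\frac{\mu(x)}{\E_r\mu(x)},\qquad\qquad \lambda(b):=\frac dN\big(\Delta(2b)-\Delta(b)\big),\\
u_q(b,r)&:=\av_i\frac1q\log\Big(\av_{\tau\in\PP_b}|F_{i,\tau}|^q*w_r(x)\Big)-\frac1p\log\mu(x).
\end{align*}
The exponent $q$ ranges over $2$, $\min(4,p_0)$, and the numbers
\[
q_l:=\max(2,p_0\K_l/\K),\qquad s_l:=\max(2,p_0n_l/N),\qquad1\le l\le k.
\]
Write $\gamma:=\gamma(p_0)$, and let $\gamma_l$ be the exponent \eqref{eq:GZK} of the system $\D_l$. Thus $\gamma_1(q)=d(1-1/q)$. By \cite[(2.1) and Corollary 5.3]{GZK},
\begin{equation}\label{eq:lowerdegree}
\gamma_l(q_l)\le\gamma,\qquad1\le l<k.
\end{equation}

\subsection{Ball inflation}
\begin{lemma}\label{lem:inflation}
Let $r\le r'$ and $q\ge1$. Suppose that $\widehat{f_{i,\alpha}}$ is supported within $O(2^{-r'})$ of a translate of a subspace $V_{i,\alpha}$. Suppose that every datum $(V_{i,\alpha_i},\rho_i)_i$ is one of those in Definition~\ref{def:transverse}, with constant at most $1/\nu$. Then
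\[
\E_{r'}\prod_i\Big(\sum_\alpha|f_{i,\alpha}|^q*w_r\Big)^{\rho_i}\lesssim\frac1\nu\prod_i\Big(\sum_\alpha|f_{i,\alpha}|^q*w_{r'}\Big)^{\rho_i}.
\]
\end{lemma}

\begin{proof}
The Kakeya--Brascamp--Lieb inequality of Zhang \cite{Zha}, in the form of \cite[Theorem 1.3]{ZK}, states that
\[
\int\prod_i\Big(\sum_\alpha g_{i,\alpha}\circ\pi_{V_{i,\alpha}}\Big)^{\rho_i}\lesssim\frac1\nu\prod_i\Big(\sum_\alpha\int g_{i,\alpha}\Big)^{\rho_i},\qquad g_{i,\alpha}\ge0.
\]
If $N=d+1$, the last factor in (B) is first removed by H\"older's inequality. Fix a dyadic cube $Q$ of side $2^{r'}$, and let $g_{i,\alpha}$ be the supremum of $|f_{i,\alpha}|^q*w_r$ on the fibres of $\pi_{V_{i,\alpha}}$ in $Q$. By the Fourier support condition, this supremum is bounded by an average along $V_{i,\alpha}^\perp$ against a rapidly decreasing weight of width $2^{r'}$. Hence the mean of $g_{i,\alpha}$ on the projection of $Q$ is $O(\inf_Q|f_{i,\alpha}|^q*w_{r'})$. The lemma follows by rescaling $Q$ to unit size.
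\end{proof}

\subsection{Frequencies of squares}\label{sec:rows}
Let $F$ have scale $b$, and let $\tau,\tau'\in\PP_b$ be at distance $O(2^{-b})$. Every frequency $\xi$ of $F_\tau\overline{F_{\tau'}}$ has the form
\begin{equation}\label{eq:tangent}
\xi=h\cdot\nabla\Phi(c_\tau)+O(2^{-2b}),\qquad h:=(\xi_{e_1},\dots,\xi_{e_d})=O(2^{-b}).
\end{equation}
Consider a region where $|h|\sim|h_j|\sim2^{-r_0}$. Choose $j'$ with $e_j+e_{j'}\in\D$. A \emph{row} is a maximal set of cubes in $\PP_b$ that differ only in the $j'$-th coordinate. Along a row, the $(e_j+e_{j'})$-component of $h\cdot\nabla\Phi(t)$ is an affine function of $t_{j'}$ with slope $h_j$ or $2h_j$. This has two consequences.
\begin{itemize}
\item[(R1)] Within a row, $h$ and $\xi_{e_j+e_{j'}}$ determine $\tau$ up to $O(2^{r_0-b})$ choices.
\item[(R2)] The frequencies belonging to a row lie within $O(2^{-2b})$ of $2^{-r_0}\Sigma$, where $\Sigma$ is a $(d+1)$-dimensional graph with bounded $C^2$ norm.
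\end{itemize}

\subsection{A system of inequalities}
\begin{lemma}\label{lem:system}
The following hold up to errors $o(m)$.
\begin{enumerate}
\item[(a)] $\Delta(0)=0$, and $0\le\Delta(r')-\Delta(r)\le N(r'-r)$ for $r\le r'$.
\item[(b)] $-db-Nr\le u_q(b,r)\le-\gamma b-\Delta(r)/p_0$.
\item[(c)] $u_q\le\alpha u_{q'}+(1-\alpha)u_{q''}$ if $0\le\alpha\le1$ and $\frac1q\ge\frac\alpha{q'}+\frac{1-\alpha}{q''}$.
\item[(d)] $u_q(b,lb')\le\gamma_l(q)(b'-b)+u_q(b',lb')$ for $b\le b'$ and $l<k$.
\item[(e)] $u_q(b,r)\le u_q(b,r')+\frac{n_l}{qN}(\Delta(r')-\Delta(r))$ for $r\le r'\le(l+1)b$ and $l<k$.
\item[(f)] Let $p_0=2\K/d$, and put $e(b):=\lambda(b)-2u_2(b,b)+2u_2(b,2b)$. Then
\[
4u_2(b,b)-4u_4(b,2b)\le Ce(b)+\max_{b\le r\le2b}\Big(\frac{d+1}N\big(\Delta(2b)-\Delta(r)\big)-(2b-r)\Big).
\]
\end{enumerate}
\end{lemma}

Note that $p_0\ge4$ in (f), because $\K\ge\K_2\ge2d$.

\begin{proof}
The lower bound in (a) is \eqref{eq:markov} with $\Psi=1$, and the upper bound is trivial. The lower bound in (b) follows from \eqref{eq:dominated} and the triangle inequality. For the upper bound, let $\Psi=\av_\tau|F_{i,\tau}|^p*(w^{1/2})_r$. By \eqref{eq:eps} we have $\int\Psi\le2^{\epsilon m-p\gamma(p)b}$, and we use the second bound in \eqref{eq:markov}. By Bernstein's inequality, passing from $p$ and $w^{1/2}$ to $p_0$ and $w$ costs $2^{O(\epsilon m)}$.

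Part (c) is H\"older's inequality. Part (d) is \eqref{eq:GZK} for $\D_l$, localized to balls of radius $2^{lb'}$ as in \cite[Section 2.4]{GZK}. For (e), note that $\widehat{F_{i,\tau}}$ is supported within $O(2^{-(l+1)b})$ of a translate of $V^{(l)}(c_\tau)$. Apply Lemma~\ref{lem:inflation} with the data (A), and apply \eqref{eq:markov} to the product on its left-hand side.

We turn to (f). Fix $i$, and let $g_\tau:=|F_{i,\tau}|^2*w_b$ and $g:=\av_\tau g_\tau$. Decompose $g$ by $O(m)$ smooth multipliers in the variable $h$. One of them is supported where $|h|\lesssim2^{-2b}$, and for it we put $r_0:=2b$. Each of the others is supported where $|h|\sim|h_j|\sim2^{-r_0}$, for some $j$ and some $b\le r_0<2b$. One multiplier $P$ satisfies $g(x)\lesssim m|Pg(x)|$. For each row $\ell$, put
\[
g_\ell:=\av_{\tau\in\ell}Pg_\tau,\qquad v(r):=\log\av_\ell|g_\ell|^2*w_r(x).
\]
The frequencies of $g_\ell$ are $O(2^{-r_0})$. By Bernstein's inequality, and by (R1) and local orthogonality,
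\begin{equation}\label{eq:v-ends}
2\log g(x)\le v(r_0)+o(m),\qquad v(2b)\le r_0-2b+\log\av_\tau|F_{i,\tau}|^4*w_{2b}(x)+o(m).
\end{equation}
For $r_0=2b$, the second inequality is simply Cauchy--Schwarz.

Let $r_0\le r\le r'\le\min(2r-r_0,2b)$. Split $g_\ell=\sum_\alpha g_{\ell,\alpha}$ by a smooth partition of frequency space at scale $2^{-r}$. By (R2), each $\widehat{g_{\ell,\alpha}}$ is supported within $O(2^{-r'})$ of a $(d+1)$-plane. By local orthogonality, $\sum_\alpha|g_{\ell,\alpha}|^2*w_s\sim|g_\ell|^2*w_s$ for $s\ge r$. The system $\D$ is not exceptional here, so we may use the data (B) in Lemma~\ref{lem:inflation}, with $q=2$ and with the $g_{\ell,\alpha}$ in the last factor. Together with \eqref{eq:markov}, this gives
\[
(1-\vartheta)\frac{2N}d\big(u_2(b,r)-u_2(b,r')\big)+\frac{\vartheta N}{d+1}\big(v(r)-v(r')\big)\le\Delta(r')-\Delta(r)+O(\epsilon m).
\]
That is,
\[
v(r)-v(r')\le\frac{d+1}N\big(\Delta(r')-\Delta(r)\big)+Ce(r,r')+O(\epsilon m),
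\]
where $e(r,r'):=\frac dN(\Delta(r')-\Delta(r))-2u_2(b,r)+2u_2(b,r')$. The quantity $e(r,r')$ is additive in the interval. By (e), it is non-negative up to $O(\epsilon m)$.

Since $v$ is Lipschitz, we may skip the first $\epsilon m$ scales after $r_0$. We then reach $2b$ in $O(\log(1/\epsilon))$ steps, and obtain
\[
v(r_0)-v(2b)\le\frac{d+1}N\big(\Delta(2b)-\Delta(r_0)\big)+Ce(b)+o(m).
\]
Combine this with \eqref{eq:v-ends} and average over $i$.
\end{proof}

Divide all scales and all values by $m$, and take limits along an ultrafilter on the sequence of counterexamples. Rounding is harmless, since all quantities are Lipschitz in $r$. We obtain functions of small real arguments, still denoted by $u_q$ and $\Delta$, that satisfy (a)--(f) exactly. By the choice of $x$, for all $r>0$,
\begin{equation}\label{eq:contrary}
\Delta(r)\le(N-\eta)r\ \text{ if }\Gamma(p_0)=\Gamma_d(p_0),\qquad
\Delta(r)\ge\eta r\ \text{ if }\Gamma(p_0)=\Gamma_0(p_0).
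\end{equation}

\subsection{Reduction to equalities}
Put $a_q(b,r):=-u_q(b,r)-\gamma b-\Delta(r)/p_0$, and
\[
\sT_l(b):=a_{s_l}(b,lb),\qquad\sQ_l(b):=a_{q_l}(b,(l+1)b).
\]
By (b), these lie between $0$ and $Cb$. As in \cite{GZK}, let $\beta_1:=1$, and define the other $\alpha_l,\beta_l\in[0,1]$, $l<k$, by
\[
\frac N{n_l}=\alpha_l\frac N{n_{l+1}}+(1-\alpha_l)\frac\K{\K_l},\qquad
\frac\K{\K_l}=\beta_l\frac N{n_l}+(1-\beta_l)\frac\K{\K_{l-1}}.
\]
Note that $0<\alpha_1<1$. Put $b':=(l+1)b/l$. From (a), (c), (d), (e), and \eqref{eq:lowerdegree} we get
\begin{equation}\label{eq:web}
\begin{split}
\sT_l(b)&\ge\alpha_l\sT_{l+1}(b)+(1-\alpha_l)\sQ_l(b),\\
\sQ_l(b)&\ge\beta_l\sT_l(b')+(1-\beta_l)\sQ_{l-1}(b').
\end{split}
\end{equation}
Let $T_l:=\liminf_{b\to0}b^{-1}(\sT_l(b)+\sT_l(3b/2))$, and define $Q_l$ in the same way. Then the numbers
\[
T_l-\alpha_lT_{l+1}-(1-\alpha_l)Q_l,\qquad Q_l-\tfrac{l+1}l\big(\beta_lT_l+(1-\beta_l)Q_{l-1}\big)
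\]
are non-negative for $l<k$. The eigenvector identity \cite[Theorem 3.3]{GZK} says that their sum, with the respective weights $n_l$ and $\K_l/(l+1)$, equals $-n_{k-1}\alpha_{k-1}T_k$. Since $T_k\ge0$, they all vanish. In particular,
\[
T_1=\alpha_1T_2+(1-\alpha_1)Q_1,\qquad Q_1=2T_1.
\]

Choose $b_\nu\to0$ along which the lower limit $T_1$ is attained. Replace $u_q$ and $\Delta$ by ultralimits of $u_q(b_\nu\cdot,b_\nu\cdot)/b_\nu$ and $\Delta(b_\nu\cdot)/b_\nu$. The new functions satisfy (a)--(f), \eqref{eq:contrary}, and \eqref{eq:web} for all positive arguments. They also satisfy $\sT_l(b)+\sT_l(3b/2)\ge T_lb$ and $\sQ_l(b)+\sQ_l(3b/2)\ge Q_lb$, with equality for $\sT_1$ at $b=1$.

If equality holds for $\sT_1$ at some $b$, then the identities above force equality in \eqref{eq:web}, with $l=1$, at both $b$ and $3b/2$. They also force equality for $\sT_1$ at $2b$. By induction, for all $b\in\{2^i,\frac32 2^i:i\ge0\}$,
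\begin{align}
u_{s_1}(b,b)-\frac{N}{p_0d}\lambda(b)&=\alpha_1u_{s_2}(b,2b)+(1-\alpha_1)u_{q_1}(b,2b),\label{eq:E1}\\
u_{q_1}(b,2b)&=\gamma b+u_{s_1}(2b,2b).\label{eq:E2}
\end{align}

\subsection{Conclusion of the proof of Theorem~\ref{thm:dichotomy}}
Comparing \eqref{eq:E2} with (c), (d), and \eqref{eq:lowerdegree}, we find that $u_{q_1}(2b,2b)=u_{s_1}(2b,2b)$ and
\[
\gamma=\gamma_1(q_1)=\max(d/2,\,d-\K/p_0).
\]
Thus the first bound in \eqref{eq:contrary} applies if $p_0\ge2\K/d$, and the second applies if $p_0\le2\K/d$.

Let $b\ge2$ belong to the set above. Write $\lambda:=\lambda(b)$ and $U:=u_{s_1}(b,b)=u_{q_1}(b,b)$. By (c) and (e),
\begin{equation}\label{eq:line}
u_q(b,2b)\ge U-\lambda/q,\qquad q\in\{q_1,s_2\}.
\end{equation}
Moreover, $\alpha_1/s_2+(1-\alpha_1)/q_1\le N/(p_0d)$, with equality exactly when $p_0\ge2\K/d$.

\emph{Suppose that $p_0<2\K/d$.} Then \eqref{eq:E1} and \eqref{eq:line} give $\lambda=0$. Hence $\Delta$ is bounded, contrary to \eqref{eq:contrary}.

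In the remaining cases, \eqref{eq:E1} forces equality in \eqref{eq:line}.

\emph{Suppose that $p_0>2\K/d$.} Then $2<q_1<s_2$, and (c) gives $u_2(b,2b)\ge U-\lambda/2$. On the other hand, (c), (d), and \eqref{eq:E2} give
\[
u_2(b,2b)\le\frac{db}2+u_{s_1}(2b,2b)=U-\frac\lambda{q_1}-db\Big(\frac12-\frac1{q_1}\Big).
\]
Hence $\lambda\ge db$. This means that $\Delta(r)/r\to N$ as $r\to\infty$, contrary to \eqref{eq:contrary}.

\emph{Suppose that $p_0=2\K/d$.} Then $q_1=2$, so $e(b)=0$. Since $\K/N\ge\K_2/n_2$, we have $s_2\ge2\K_2/d\ge4$, and (c) gives $u_4(b,2b)\le U-\lambda/4$. By (f) and (a), some $r\in[b,2b]$ satisfies
\[
\lambda\le\frac{d+1}N\big(\Delta(2b)-\Delta(r)\big)-(2b-r)\le\frac dN\big(\Delta(2b)-\Delta(r)\big)\le\lambda.
\]
Therefore $\Delta$ is constant on $[b,r]$ and has slope $N$ on $[r,2b]$. The intervals $(b,2b)$ cover $(2,\infty)$, so $\Delta$ is convex there, with slopes in $\{0,N\}$. Hence $\Delta(r)/r$ tends to $0$ or to $N$, contrary to \eqref{eq:contrary}.\qed

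\section{Estimates without loss}\label{sec:lossless}

Let $Ef(x):=\int_{[0,1]^d}f(t)e^{2\pi ix\cdot\Phi(t)}\,dt$. We postpone the proof of the following estimate to Appendix~\ref{sec:restriction}.

\begin{proposition}\label{prop:restriction}
There is $\pres\le p_+$ such that $\|Ef\|_q\lesssim\|f\|_q$ for all $q>\pres$. Unless $\bfk=(1,2)$ and $k=2$, we can take $\pres<p_+$.
\end{proposition}

\subsection{Local estimates}
Let $F$ have scale $b$, and let $q>\pres$. Then
\begin{equation}\label{eq:local}
\int_{Q_b(y)}(F^*)^q\lesssim2^{qdb}\av_{\tau\in\PP_b}\big(|F_\tau|*w_b(y)\big)^q.
\end{equation}
To see this, multiply $F$ by a band-limited bump function adapted to $Q_b(y)$. The Fourier transform of the $\tau$-th piece is then $O(2^{Nb}|F_\tau|*w_b(y))$, and it is supported within $O(2^{-b})$ of $\Phi(c_\tau)$. Foliate the support by translates of the graph of $\Phi$, and use Proposition~\ref{prop:restriction} on each of them.

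Next, let $\hat f$ be supported in a translate of a centred parallelepiped, and let $T$ be a fixed multiple of its polar body. If $Y$ is finite and $n(y)\ge|Y\cap(y+T)|$, then for $u\ge1$
\begin{equation}\label{eq:sampling}
\sum_{y\in Y}\frac{|f|^u*w_b(y)}{n(y)}\lesssim|T|^{-1}\|f\|_u^u.
\end{equation}
Indeed, tile $\R^N$ by translates of a parallelepiped $T'$ that is comparable to $T$ and satisfies $T'-T'\subseteq T$. The weights $1/n(y)$ in one tile sum to at most $1$. For every $z$, the suprema of $|f(\cdot-z)|^u$ on the tiles sum to $O(|T|^{-1}\|f\|_u^u)$.

Finally, put
\[
\|z\|_{b,t}:=\max_{\bfa\in\D}2^{-b|\bfa|}|z\cdot\partial^\bfa\Phi(t)|,\qquad\|z\|_\tau:=\|z\|_{b,c_\tau}\quad(\tau\in\PP_b).
\]
The unit ball of $\|\cdot\|_\tau$ is dual to $\U(\tau)$, up to constants, and has volume $\sim2^{\K b}$. We have $\|z\|_{b,t}\sim\|z\|_\tau\gtrsim2^{-kb}|z|$ for $t\in\tau$, and $\sup_t\|z\|_{b,t}\sim2^{-b}|z|$. By the Remez inequality for polynomials, every cube $I$ satisfies
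\begin{equation}\label{eq:remez}
\Big|\Big\{t\in I:\|z\|_{b,t}\le\rho\sup_{t'\in I}\|z\|_{b,t'}\Big\}\Big|\lesssim\rho^{1/k}|I|,\qquad z\ne0.
\end{equation}

\subsection{Proof of Proposition~\ref{prop:isolated}}
Since $(\D,p_0)$ is not exceptional, we can fix $q$ with $\max(\pres,p_0/2)<q<p_0$. Let $p\ge(q+p_0)/2$, and put $s:=q/(p-q)\ge1$ and $\alpha:=(1-q/p)/2$. Define
\[
\Lambda_i:=2^{(1+\alpha)^i},\qquad b_0:=\lfloor r/(4k)\rfloor,\qquad b_{i+1}:=b_i+\lceil8ks\log_2\Lambda_i\rceil.
\]
Let $I$ be the least index with $\Lambda_I\ge2^{\eta r}$. For small $\eta$ we have $b_I\le r/(2k)$.

Put $\mu:=(F^*)^p$, and discard the points where it vanishes. For $x\in X$, let $i\ge0$ be the least index such that
\[
\int_{Q_{b_l}(x)}\mu\le\Lambda_l\,\mu(x)\qquad\text{for all }i<l\le I.
\]
Then $i<I$ and $\int_{Q_{b_i}(x)}\mu\ge\Lambda_i\mu(x)/2$. Let $X_i$ be the set of points with index $i$, and put $b:=b_i$. Let $Y$ contain one point of $X_i$ from each dyadic cube $Q$ of side $2^b$ that meets $X_i$. By monotone convergence we may assume that $Y$ is finite.

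On $X_i\cap Q$ we have $\mu\le2\Lambda_i^{-1}\big(\int_Q(F^*)^q\big)^{p/q}$. Hence \eqref{eq:local} gives
\begin{equation}\label{eq:class}
\int_{X_i}\mu\lesssim\Lambda_i^{-2\alpha}2^{pdb}\sum_{y\in Y}\Big(\av_\tau\big(|F_\tau|*w_b(y)\big)^q\Big)^{p/q}.
\end{equation}

Let $n_a(y,\tau)$ be the number of $y'\in Y$ with $\|y-y'\|_\tau\le2^{ka}$. We claim that
\begin{equation}\label{eq:count}
\Big(\av_\tau n_a(y,\tau)^s\Big)^{1/s}\lesssim2^a\Lambda_i^\alpha,\qquad0\le a\le r/(2k).
\end{equation}
Only points with $|y-y'|\lesssim2^{k(a+b)}\le2^r$ are counted. Comparing masses, we see that a dyadic cube of side $2^{b_l}$, $i<l\le I$, contains at most $2\Lambda_l/\Lambda_i$ points of $Y$. A dyadic cube of side $2^r$ contains at most $\Lambda_I$ of them. Thus $O(\Lambda_i^\alpha)$ points lie within $2^{b_{i+1}}$ of $y$. Group the others according to the largest $l\le I$ with $|y-y'|\ge2^{b_l}$. The $l$-th group has $O(\Lambda_{l+1})$ members. By \eqref{eq:remez}, each of them contributes at most a constant times
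\[
\big(2^{ka+b-b_l}\big)^{1/(ks)}\le2^a\Lambda_{l-1}^{-8}\le2^a\Lambda_{l+1}^{-2}
\]
to the left-hand side of \eqref{eq:count}. This proves the claim.

For any $v_\tau\ge0$, H\"older's inequality and \eqref{eq:count} give
\begin{equation}\label{eq:holder}
\Big(\av_\tau v_\tau^q\Big)^{p/q}\lesssim2^a\Lambda_i^\alpha\av_\tau\frac{v_\tau^p}{n_a(y,\tau)}.
\end{equation}
Insert this in \eqref{eq:class} with $a=0$, and use Jensen's inequality and \eqref{eq:sampling}. Since $p\Gamma_d=pd-d-\K$, the result is
\[
\int_{X_i}\mu\lesssim\Lambda_i^{-\alpha}2^{p\Gamma_db_i}[F]_{b_i}^p.
\]
The weights $\Lambda_i^{-\alpha}$ are summable.\qed

\subsection{Proof of Proposition~\ref{prop:large}}
Fix $n$. Let $F=2^{-dn}\sum_{\theta\in\PP_n}G_\theta*\psi_\theta$, where $|G_\theta|\le1_{S_\theta}$, and put
\[
W:=2^{-(d+\K)n}\sum_\theta|S_\theta|,\qquad X:=\{x\in\mathbb Z^N:F^*(x)>\lambda\}.
\]
Let $H\ge1$ be the least constant such that $|X|\le H\lambda^{-p}W$ for all such data. It is finite by Young's inequality. By real interpolation, it suffices to show that $H\lesssim1$ for each $p>p_+$.

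We may assume $\lambda\lesssim1$. Fix $q\in(p_+,p)$ and a small $\epsilon$ with $1/\epsilon$ an integer. Put $\Lambda:=C_1H\lambda^{-p}$ with $C_1$ large, so that $1/\Lambda\ll\lambda$. We will prove that
\begin{equation}\label{eq:goal}
\lambda^q|X|\lesssim_\epsilon\Lambda^{3\epsilon}W.
\end{equation}
For small $\epsilon$ this gives $H\lesssim H^{3\epsilon}$, as required. Put $R:=\Lambda^{4k}$ and $b_i:=n-i\lceil\log_2R\rceil$. If $b_{1/\epsilon}<0$, then \eqref{eq:goal} follows from \eqref{eq:eps} at the exponent $q$. So assume that $b_{1/\epsilon}\ge0$.

\emph{Removing crowded wave packets.} Let $\nu_\theta(y):=\sum_{x\in X}(1+\|x-y\|_\theta)^{-2N}$. The set $\{\nu_\theta>\Lambda\}$ has measure $O(2^{\K n}|X|/\Lambda)$. By the definition of $H$, the parts of the $G_\theta$ on these sets contribute more than $\lambda/2$ at no more than $|X|/2$ points. Let $F'$ be formed from the remaining parts, and let $X'\subseteq X$ be the set where $(F')^*>\lambda/2$. Then $|X'|\ge|X|/2$. By the decay of $\psi_\theta$,
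\begin{equation}\label{eq:light}
|F'_\theta|\lesssim2^{-dn}\min(1,\Lambda/\nu_\theta).
\end{equation}
For $y\in X'$, let $L_y$ be the union of the cubes $\theta$ with $\nu_\theta(y)\le\Lambda^2$. It is non-empty by \eqref{eq:light}. Consequently $|X\cap Q_n(y)|\lesssim\Lambda^2$.

\emph{Near pairs.} For each $y\in X'$ there is $1\le i\le1/\epsilon$ with
\[
|X\cap Q_{b_{i-1}}(y)|\lesssim\Lambda^{2\epsilon}|X\cap Q_{b_i}(y)|.
\]
Pass to a subset $X''$ with $|X''|\gtrsim|X|$ on which $i$ is constant, and put $b:=b_i$. Let $Y$ contain one point of $X''$ from each dyadic cube of side $2^b$ that meets $X''$. Call $x$ \emph{far} from $y$ if $\sup_t\|x-y\|_{b,t}>R$. All but $O(\Lambda^{2\epsilon})$ points of $Y$ are far from a given $y$.

\emph{Far pairs.} Fix $y\in Y$. Call $\tau\in\PP_b$ \emph{bad} if $\|x-y\|_\tau\le1$ for some far $x\in X$. Let $L_y'$ be the set of $t\in L_y$ such that $L_y$ has density at least $1/\Lambda$ in every dyadic cube containing $t$. Then $|L_y\setminus L_y'|\le1/\Lambda$.

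Let $x$ be far and $z:=x-y$. Consider the maximal dyadic cubes $I$ on which $\|z\|_{b,t}\le R$. They are proper subcubes of $[0,1]^d$, and the suprema of a polynomial on a cube and on its parent are comparable. Hence $\sup_I\|z\|_{b,t}\gtrsim R$. We also have $\|z\|_{n,t}\le1$ on $I$. If $I$ meets $L_y'$, then $|I|\le\Lambda|I\cap L_y|$. Summing \eqref{eq:remez} over these cubes, we get
\[
|\{t\in L_y':\|z\|_{b,t}\le C\}|\lesssim\Lambda R^{-1/k}\,|\{t\in L_y:\|z\|_{n,t}\le1\}|.
\]
Each $t\in L_y$ is counted on the right for $O(\Lambda^2)$ points $x$. So the bad cubes meet $L_y$ in a set of measure $O(1/\Lambda)$. By \eqref{eq:light}, they contribute $O(1/\Lambda)\ll\lambda$ to $F'$ on $Q_b(y)$.

Now apply \eqref{eq:local} to the sum of the $F'_\tau$ over the cubes that are not bad for $y$. For these cubes, only $O(\Lambda^{2\epsilon})$ points $y'\in Y$ satisfy $\|y-y'\|_\tau\le1$. Summing over $y$ with \eqref{eq:sampling}, and then using \eqref{eq:eps} between the scales $b$ and $n$, we obtain
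\[
\lambda^q|X''|\lesssim\Lambda^{2\epsilon}2^{q\Gamma_d(q)b}\sum_{\tau\in\PP_b}\|F'_\tau\|_q^q\lesssim\Lambda^{3\epsilon}W.
\]
In the last step we used $2^{n-b}\le\Lambda^{C/\epsilon}$. This proves \eqref{eq:goal}.\qed

\section{Conclusion of the proof of Theorem~\ref{thm:main}}\label{sec:conclusion}

\subsection{Exponents above $p_-$}
The range $p>p_+$ is Proposition~\ref{prop:large}. Let $p_-<p\le p_+$, and let $D(n)$ be the best constant in $\|F\|_p\le D(n)2^{\Gamma n}[F]_n$. Theorem~\ref{thm:step} applies with $p_0=p$, $m=n$, and $\Omega=\emptyset$. After affine scaling it gives
\[
D(n)\le C\max_{n'\le(1-c)n}D(n')
\]
for large $n$. Iterating $O(\log n)$ times, we get $D(n)\lesssim n^C$.

\subsection{Flat points}
For $p\le p_-$ we work with restricted type estimates. Fix $n_0\ge2$. Call $F$ \emph{normalized} if it has some scale $n\le n_0$ and $\|F_\theta\|_\infty\le2^{-dn/2}$ for all $\theta\in\PP_n$. Put $\En(F):=\sum_\theta\|F_\theta\|_2^2$. Let $H(p)$ be the least constant $\ge1$ such that
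\[
\int|F|^p\le H(p)\,\En(F)
\]
for all normalized $F$. It is finite, and $H(2)\lesssim1$. Applying the definition to the rescaled functions $2^{db/2}F_\tau$, we find that
\begin{equation}\label{eq:H-scaled}
2^{p\Gamma_0b}[F]_b^p\le H(p)\En(F).
\end{equation}

Consider the operator $(G_\theta)\mapsto2^{-dn/2}\sum G_\theta*\psi_\theta$, with the measure $\av_\theta\int$ on its domain. It is bounded on $L^2$, and it has restricted type $(p,p)$ with constant $O(H(p)^{1/p})$. Let $p_0\le p_-$. By real interpolation, its norm on $L^{p_0-2\epsilon}$ is $O(\epsilon^{-C}H(p_0-\epsilon))$. Interpolation with the trivial $L^\infty$ bound reaches $p_0$ at the cost $2^{C\epsilon n}$. Taking $n_0=n$ and $\epsilon\sim1/n$, we see that the logarithmic bound at $p_0$ follows from
\begin{equation}\label{eq:H-goal}
H(p_0-\epsilon)\lesssim(n_0/\epsilon)^C\qquad\text{for small dyadic }\epsilon.
\end{equation}
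If \eqref{eq:H-goal} holds without the factor $n_0^C$, then there is no loss for $p<p_0$.

\begin{lemma}\label{lem:flat}
Let $p>2$, and let $\eta$ be small in terms of $p$. Let $F$ be normalized of scale $n\ge m$, with $m$ large. Let $\Omega$ be the set of points that are $(r,\eta)$-flat for some $r\in[cm,m]$. Then, locally uniformly in $p$,
\[
\int_{\Omega\cap\{|F|>2^{dm}\}}|F|^p\lesssim2^{-c'm}H(p)\En(F).
\]
\end{lemma}

\begin{proof}
Let $\chi$ be a bump function equal to $1$ on the unit ball of $\R^d$. Let $P_a$ be the multiplier $\chi(2^ah)$, with $h$ as in \eqref{eq:tangent}, and put $g_a:=(P_a-P_{a+1})|F|^2$. Then
\[
|F|^2*w_r=(P_n|F|^2)*w_r+\sum_{r\le a<n}g_a*w_r.
\]
Only pairs of cubes in $\PP_a$ at distance $O(2^{-a})$ contribute to $P_a|F|^2$ and to $g_a$. In particular, the first term is $O(1)$.

Split the multiplier of $g_a$ into parts with $|h|\sim|h_j|$, and group the pairs by rows. By (R1), the terms in one row are reproduced by multipliers with boundedly overlapping supports and $L^1$-bounded kernels. By interpolation, the $L^{p/2}$ norm of their sum is bounded by the $\ell^u$ sum of their norms, where $u$ is the smaller of $p/2$ and its conjugate exponent. Sum over the rows, and use H\"older's inequality and \eqref{eq:H-scaled}. This gives
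\[
\|g_a\|_{p/2}\lesssim2^{-(1-1/u)a}2^{2\Gamma_0a}[F]_a^2\le2^{-(1-1/u)a}\big(H(p)\En(F)\big)^{2/p}.
\]
At an $(r,\eta)$-flat point with $|F|>2^{dm}$ we have $|F|^2\lesssim2^{\eta r}\sum_{a\ge r}|g_a|*w_r$. The lemma follows if $\eta<1-1/u$.
\end{proof}

\subsection{The exponent $p_-$}
Suppose that $(d,k_1)\ne(2,1)$. We have
\[
p(\Gamma_j-\Gamma_0)=(p-2)(j-d/2)-(\HH_j-j),
\]
and $\HH_j>j$ unless $j=k_1=1$. It follows that $p_->2$, and that $\Gamma_*(p)\le\Gamma_0(p)-c\epsilon$ for $p=p_--\epsilon$ with $\epsilon$ small.

Let $F$ be normalized and let $m$ be large. The set $\{|F|>2^{dm}\}$ is empty unless $m\le n$. On this set we use Theorem~\ref{thm:step} with $p_0=p_-$, together with \eqref{eq:H-scaled} and Lemma~\ref{lem:flat}. On its complement we lower the exponent. For $2\le\tilde p<p$ this gives
\[
H(p)\le C2^{-c\epsilon m}H(p)+2^{dm(p-\tilde p)}H(\tilde p).
\]
Take $m=\lceil C_1/\epsilon\rceil$ with $C_1$ large, and absorb the first term. The choice $\tilde p=2$ shows that $H(p_--\epsilon_0)\lesssim1$ for a fixed small $\epsilon_0$. The choice $\tilde p=p-\epsilon$ shows that
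\[
H(p_--\epsilon)\le C\,H(p_--2\epsilon).
\]
Hence $H(p_--\epsilon)\lesssim\epsilon^{-C}$, uniformly in $n_0$. This proves Theorem~\ref{thm:main} for $(d,k_1)\ne(2,1)$.

\subsection{Ruled surfaces}
It remains to prove \eqref{eq:H-goal} when $d=2$, $k_1=1$, $2<p_0\le p_\pm=\K$, and $(\D,p_0)$ is not exceptional. Here $\Gamma_1=\Gamma_0$, so the narrow cubes gain nothing when $p$ is lowered. We eliminate them by passing to a bilinear constant. Throughout, $p=p_0-\epsilon$.

\emph{Bilinear reduction.} For a dyadic rectangle $R$ with sides $2^{-a_1},2^{-a_2}$, put $F_R:=\sum_{\theta\subseteq R}F_\theta$ and $a:=\max(a_1,a_2)$. Write $R'\sim R''$ if, in each coordinate, the sides of $R'$ and $R''$ have equal length and do not touch, while their parents do. For $1\le a_0\le n$ we claim that
\begin{equation}\label{eq:whitney}
|F|\lesssim\max_{R'\sim R'',\ a\le a_0}a^4|F_{R'}F_{R''}|^{1/2}+a_0^2\max_{R:\,a=a_0}|F_R|.
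\end{equation}
Let $f$ be an additive function of dyadic intervals. Grow a tree from $[0,1]$ by keeping a child $I$ of generation $i$ when $|f(I)|\ge i^{-2}|f([0,1])|/100$. If all generations before the $i$-th have at most three members, then the $i$-th generation accounts for at least half of $|f([0,1])|$. In particular, it is not empty.

Apply this to $f(I)=F_{[0,1]\times I}(x)$. If the members of each generation up to $a_0$ touch one another, we obtain the second term of \eqref{eq:whitney}. Otherwise the first generation in which they do not provides two intervals $I',I''$. Now grow the trees of $I\mapsto F_{I\times I'}(x)$ and $I\mapsto F_{I\times I''}(x)$. As long as each member of one tree touches each member of the same generation of the other, both generations have one to three members. If this persists up to $a_0$, we obtain the second term. Otherwise we obtain the first.

Let $H'(p)\ge1$ be the least constant such that $\int|F_{R'}F_{R''}|^{p/2}\le H'(p)\En(F)$ for all normalized $F$ and all squares $R'\sim R''$ of side $1/4$. For general rectangles, group the cubes $\theta$ into rectangles of the same shape with shorter side $2^{-n}$, and dilate $t_1$ and $t_2$ separately. Each group has $2^{|a_1-a_2|}$ members, so the resulting function is $O(2^{-\min(a_1,a_2)})$ times a normalized one. Therefore
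\begin{equation}\label{eq:rectangles}
\begin{split}
\int|F_{R'}F_{R''}|^{p/2}&\lesssim2^{-(p-2)\min(a_1,a_2)}H'(p)\,\En(F_{R'}+F_{R''}),\\
\int|F_R|^p&\lesssim2^{-(p-2)\min(a_1,a_2)}H(p)\,\En(F_R).
\end{split}
\end{equation}
Take $a_0=n$ in \eqref{eq:whitney}. The functions in its last term satisfy $|F_R|\le1$, and hence $\int|F_R|^p\lesssim\En(F_R)$. It follows that
\begin{equation}\label{eq:HH}
H(p)\lesssim n_0^CH'(p).
\end{equation}

Now let $F'=F_{R'}$ and $F''=F_{R''}$ be as in the definition of $H'$, and let $m\le n$ be large. The two functions $F'\pm F''$ have the same broad and narrow cubes in the sense of Section~\ref{sec:step}, with $i=d=2$.

\emph{Narrow cubes.} Let $f',f''$ have scale $\kappa$ and be carried by $O(2^\kappa)$ cubes in $R'$ and $R''$, respectively. We claim that
\begin{equation}\label{eq:bilinear}
\int|f'f''|^{p/2}\lesssim2^{(p-2-c)\kappa}\big([f']_\kappa[f'']_\kappa\big)^{p/2}.
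\end{equation}
By slicing, we may assume that $\Phi(t)=(t_1,t_2,t_1t_2)$. For this surface, Lee \cite{Lee} and Vargas \cite{Var} proved that $\|Eg'\,Eg''\|_{q/2}\lesssim\|g'\|_2\|g''\|_2$ if $q>10/3$ and $g',g''$ are supported in $R',R''$. Localize this to cubes of side $2^\kappa$ as in \eqref{eq:local}, use H\"older's inequality in $\tau$, and sum over the cubes. We obtain \eqref{eq:bilinear} at the exponent $q$, with the factor $2^{(3q/2-4)\kappa}$. For $q<4$ this is smaller than $2^{(q-2)\kappa}$ by a power of $2^\kappa$. Bilinear interpolation with the trivial bounds at the exponents $2$ and $\infty$ gives \eqref{eq:bilinear}.

On a narrow cube $B$, the functions $F'\phi_B$ and $F''\phi_B$ have this form up to the error \eqref{eq:insignificant}. By \eqref{eq:H-scaled}, the narrow cubes contribute $O(2^{-cm}H(p)\En(F))$ to $\int|F'F''|^{p/2}$.

\emph{Broad cubes.} Use $|F'F''|^{1/2}\le\max_\pm|F'\pm F''|$ and apply $(*)$ to $F'\pm F''$. On the set where $|F'F''|^{1/2}>2^{2m}$, the negligible part and the flat points again contribute $O(2^{-cm}H(p)\En(F))$, by \eqref{eq:H-scaled} and Lemma~\ref{lem:flat}.

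Isolated points occur only for $p_0=\K$. Write $F$ for $F'\pm F''$, and return to \eqref{eq:class}. Apply \eqref{eq:whitney} to each $F_\tau$, with $a_0=\lfloor r/(2k)\rfloor$ and with side lengths measured relative to $\tau$. Use Minkowski's inequality in $a$, and then \eqref{eq:holder} with the same $a$. The body dual to the Fourier support of $F_{R'}F_{R''}$, or of $F_R$, lies in $\{\|z\|_\tau\lesssim2^{ka}\}$ and has volume $\gtrsim2^{\K b+2a}$. Hence \eqref{eq:sampling} gives
\[
\int_{X_i}|F|^p\lesssim\Lambda_i^{-\alpha}2^{p\Gamma_2b}\Big(\sum_{R'\sim R''}2^{-a/2}\int|F_{R'}F_{R''}|^{p/2}+2^{-a_0/2}\sum_{R:\,a=a_0}\int|F_R|^p\Big),
\]
where the sums run over rectangles inside the cubes of $\PP_b$. There are $O(a)$ shapes for each $a$, and $p\Gamma_2=p-2-\epsilon$. By \eqref{eq:rectangles}, the right-hand side is
\[
\lesssim\Lambda_i^{-\alpha}\big(2^{-\epsilon b}H'(p)+2^{-a_0/4}H(p)\big)\En(F).
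\]

\emph{Iteration.} We collect these estimates, and lower the exponent on the set where $|F'F''|^{1/2}\le2^{2m}$. That set is all of $\R^N$ if $m>n$. For $2\le\tilde p<p$ we obtain
\[
H'(p)\le C2^{-c\epsilon m}H'(p)+C2^{-cm}H(p)+2^{2m(p-\tilde p)}H'(\tilde p).
\]
Take $m=\lceil C_1(1/\epsilon+\log n_0)\rceil$. By \eqref{eq:HH}, the first two terms can be absorbed. As before, we get
\[
H'(p_0-\epsilon_0)\lesssim n_0^C,\qquad H'(p_0-\epsilon)\le Cn_0^{C\epsilon}H'(p_0-2\epsilon).
\]
Iterating over dyadic $\epsilon$ gives $H'(p_0-\epsilon)\lesssim(n_0/\epsilon)^C$. Together with \eqref{eq:HH}, this proves \eqref{eq:H-goal} and completes the proof of Theorem~\ref{thm:main}.

\appendix
\section{A restriction estimate}\label{sec:restriction}

We prove Proposition~\ref{prop:restriction}. Say that a system has property $\mathsf R(a,m)$, where $m\ge1$, if
\[
\int|Ef|^p\lesssim|S|^m\qquad\text{for all }p>a+m\text{ and }|f|\le1_S.
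\]
Since $|Ef|\le|S|\le1$, this implies that $E:L^q\to L^p$ whenever $p>a+m$ and $p/q<p-a$. In particular, we may take $\pres=a+m$.

\subsection{Slicing}
Split the variables as $t=(y,t')$. Write $x\cdot\Phi(t)=P(y,t')+P'(t')$, where $P$ collects the monomials that involve $y$. Put
\[
G(P,t'):=\int f(y,t')e^{2\pi iP(y,t')}\,dy,\qquad S_{t'}:=\{y:(y,t')\in S\}.
\]

\begin{lemma}\label{lem:slicing}
Suppose that the system in the variables $t'$ has property $\mathsf R(a',m')$ with $m'\le m$. Let $\mathcal J(t'_1,\dots,t'_m)\ne0$ be an integer polynomial whose total degree in the $j$-th coordinates of the $m$ points is at most $a''$, for each $j$. Suppose that every $p>\bar p$ is a sum of positive numbers $p_1,\dots,p_m$ such that
\begin{equation}\label{eq:jacobian}
|\mathcal J|\int\prod_{\nu=1}^m|G(P,t'_\nu)|^{p_\nu}\,dP\lesssim\prod_{\nu=1}^m|S_{t'_\nu}|.
\end{equation}
Then $\mathsf R(a,m)$ holds with $a=\max(\bar p-m,\,a'+a'')$.
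\end{lemma}

\begin{proof}
We first show that every subset $Z$ of the unit cube in the variables $t'$ satisfies
\begin{equation}\label{eq:determinant}
\int_{Z^m}|\mathcal J|\gtrsim_\epsilon|Z|^{m+a''+\epsilon}.
\end{equation}
Let the $t'_\nu$ be independent and uniform on $Z$. Let $h_j\le0$ be the differential entropy of the $j$-th coordinate given the earlier ones, so that $\sum h_j=\log|Z|$. The integral $\int_0^1|u-z|^{\epsilon-1}du$ is bounded uniformly in $z\in\mathbb C$. So Jensen's inequality gives
\[
(1-\epsilon)\,\E\log|t'_{\nu,j}-z|\ge h_j-C_\epsilon
\]
for every function $z$ of the earlier variables. Factor $\mathcal J$ in its last variable, and repeat this with the leading coefficient. We get $(1-\epsilon)\E\log|\mathcal J|\ge a''\log|Z|-C_\epsilon$, which implies \eqref{eq:determinant}.

Let $p>a+m$, and choose $q$ with $m+a''<p/q<p-a'$. Integrating in $P'$ first, we obtain $\int|Ef|^p\lesssim\int\|G(P,\cdot)\|_q^p\,dP$. For dyadic $\lambda,\sigma\le1$, let $Y_{\lambda,\sigma}$ be the set of $P$ for which $\{t':|G(P,t')|\sim\lambda\}$ has measure $\sim\sigma$. Integrate \eqref{eq:jacobian}, for the exponent $p-\epsilon$, over all $t'_\nu$. By \eqref{eq:determinant},
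\[
\lambda^{p-\epsilon}\sigma^{m+a''+\epsilon}|Y_{\lambda,\sigma}|\lesssim|S|^m.
\]
For small $\epsilon$ it follows that $\|Ef\|_p\lesssim\sum_{\lambda,\sigma}\lambda\sigma^{1/q}|Y_{\lambda,\sigma}|^{1/p}\lesssim|S|^{m/p}$.
\end{proof}

\begin{lemma}\label{lem:general-R}
Property $\mathsf R(a,m)$ holds with $a=\sum_{\bfa\in\D}a_d$ and $m=|\{\bfa\in\D:a_d=1\}|$.
\end{lemma}

\begin{proof}
Drury \cite{Dru} proved that the extension operator of the moment curve of degree $\kappa$ is bounded on $L^p$ for $p>\kappa(\kappa+1)/2+1$. For $\kappa=1$ this follows from the Hausdorff--Young inequality. This settles the case $d=1$.

For $d\ge2$ we use induction, with $y=t_d$. Write $P=\sum_{i\ge1}y^iP_i(t')$. The polynomials $P_i$ range over monomial spaces of dimensions $m=m_1\ge m_2\ge\cdots$. Use the values $P_i(t'_\nu)$ with $\nu\le m_i$ as coordinates, and let $\mathcal J$ be the Jacobian, a product of generalized Vandermonde determinants. Let $\kappa_\nu$ be the largest $i$ with $m_i\ge\nu$.

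The first $\kappa_\nu$ coefficients of $P(\cdot,t'_\nu)$ are the coordinates with index $\nu$. The others depend only on coordinates with smaller index. We integrate in the order $\nu=m,\dots,1$, each time absorbing the frozen coefficients into $f$ and using Drury's theorem. This proves \eqref{eq:jacobian} with
\[
\bar p=\sum_\nu\big(\kappa_\nu(\kappa_\nu+1)/2+1\big)=a+m.
\]
Since the $k_j$ increase, interchanging two coordinates shows that $m'\le m$, that we may take $a''=\sum_{\bfa:\,a_d\ge1}a_{d-1}$, and that $a'+a''=\sum_\bfa a_{d-1}\le a$.
\end{proof}

\subsection{Comparison with $p_+$}
For $d=1$ we have $a+m=k(k+1)/2+1<p_+$. Let $d\ge2$. By definition,
\[
p_+\ge\max(2\K/d,\ \K-\HH_{d-1}+1).
\]
Moreover,
\[
\K-\HH_{d-1}+1-(a+m)=\sum_{\bfa:\,a_d\ge1}(|\bfa|-a_d)-(m-1)\ge0.
\]
For $k\ge3$ this inequality is strict, because $\D$ contains $e_1+2e_d$ or $e_1+e_2+e_d$.

Let $k=2$, and let $s$ be the number of indices with $k_j=2$. If $s>d/2$, then $a+m=2d+2<2d+4s/d=2\K/d$. Apart from $\bfk=(1,2)$, all other cases have $k_1=k_2=1$, and there
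\[
p_+\ge\K-\HH_{d-1}+1=2d+2(k_d-1).
\]
The extension operator of $(t_1,t_2,t_1t_2)$ is bounded on $L^p$ for $p>10/3$ by \cite{Lee,Var}. This settles $d=2$.

For $d\ge3$, apply Lemma~\ref{lem:slicing} with $y=(t_1,t_2)$ and $m=d-1$. Now $P=t_1P_1(t')+t_2P_2(t')+ut_1t_2$, where $P_1,P_2$ are affine. Use $u$ and the values $P_1(t'_\nu),P_2(t'_\nu)$ as coordinates. The Jacobian is the square of an affine determinant, so $a''=2$. Apply the Hausdorff--Young inequality for $\nu\ge2$, and the estimate just quoted for $\nu=1$. This gives \eqref{eq:jacobian} with $\bar p=2d-2/3$. By Lemma~\ref{lem:general-R} we have $a'=d-2+2(k_d-1)$ and $m'=d-2$. Hence we may take
\[
\pres=\max\big(2d-\tfrac23,\ 2d-1+2(k_d-1)\big)<p_+.
\]
This completes the proof of Proposition~\ref{prop:restriction}.

\end{document}
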